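\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cW}{\mathcal W}
\newcommand{\dd}{\mathrm d}
\newcommand{\Law}{\mathrm{Law}}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\poly}{\mathfrak p}
\newcommand{\ep}{\varepsilon}

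\title{Uniqueness in law and weak approximation for fractional stochastic differential equations with H\"older diffusion and measurable drift}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study multidimensional stochastic differential equations driven by a fractional Brownian motion with Hurst index $H\in(1/2,1)$. The drift is only bounded and measurable. The diffusion coefficient is bounded, uniformly elliptic and $\alpha$-H\"older with $\alpha>1/H-1$, the condition that makes the equation meaningful in Young's sense. We prove that a weak solution exists and that its law is unique. The Euler--Maruyama scheme converges to it at a polynomial rate, in total variation at finitely many times and in the L\'evy--Prokhorov metric on the path space. The general uniqueness theorems known to us need $\alpha>1/(2H)$ and a drift of H\"older order above $1-1/(2H)$. Our proof conditions on the part of the noise that links different time intervals, and uses neither Girsanov's theorem nor a Kolmogorov equation.
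\end{abstract}

\noindent\textbf{Keywords:} Fractional Brownian motion; uniqueness in law; weak approximation; Euler--Maruyama scheme.

\noindent\textbf{2020 Mathematics Subject Classification:} 60H10; 60G22; 60H35; 65C30.

\tableofcontents

\section{Introduction}

Let $B$ be a $d$-dimensional fractional Brownian motion with Hurst index $H\in(1/2,1)$. This paper concerns the stochastic differential equation (SDE)
\begin{equation}\label{sde}
\dd X_t=b(t,X_t)\,\dd t+\sigma(X_t)\,\dd B_t,\quad t\in[0,T],\qquad X_0=\xi\in\R^n,
\end{equation}
where the integral against $B$ is a Young integral. We have two goals. The first is to show that non-degenerate noise determines the law of $X$, with no more regularity of the coefficients than is needed to write the equation. The second is to estimate the L\'evy--Prokhorov distance
\begin{equation}\label{goal}
d_\LP\big(\Law(X),\Law(\poly[X^\pi])\big)
\end{equation}
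between the solution and the linear interpolation $\poly[X^\pi]$ of the Euler--Maruyama scheme on a partition $\pi$.

For Brownian motion, the first goal is achieved by the theorem of Stroock and Varadhan \cite{SV}: uniqueness in law holds for a bounded measurable drift and a bounded, continuous, uniformly elliptic diffusion coefficient. That theorem rests on the Markovian structure, as does the classical analysis of weak errors. Kulik and Scheutzow \cite{KS} used generalized couplings to prove uniqueness in law for Brownian equations with memory in the coefficients, when $\sigma$ is H\"older of order above $1/2$. Hamaguchi and Taguchi \cite{HT} developed this into a quantitative theory of \eqref{goal} for such equations. Their work is our starting point. We ask whether a weak theory exists when the memory lies in the noise, so that the solution is neither a Markov process nor a semimartingale.

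For \eqref{sde} there is a wide gap between existence and uniqueness. If $b=0$ and $\sigma$ is bounded and $\alpha$-H\"older, solutions exist for $\alpha>1/H-1$. The deterministic theory gives uniqueness only with one more derivative \cite{Lyons,NR,Davie}. For elliptic $\sigma$, Matsuda and Mayorcas \cite{MM} obtained pathwise uniqueness for $\alpha>1/(2H)$. For general drifts, the uniqueness theorems for $H>1/2$ ask that $b$ be H\"older of order above $1-1/(2H)$. See \cite{NO,CG,GG} for additive noise and \cite{DG} for smooth $\sigma$. This exponent is also the one required by Girsanov's theorem. The results of Butkovsky and Mytnik \cite{BM} and of Butkovsky, L\^e and Matsuda \cite{BLM} on more singular drifts concern additive noise with $H\le1/2$. Han \cite{Han} recently proved weak uniqueness for the stochastic heat equation with a non-degenerate H\"older coefficient of any order; that equation is Markovian and of It\^o type. Convergence rates for the Euler--Maruyama scheme are known for smooth coefficients \cite{NN}, including functional ones \cite{GLLT}, and for additive noise with a drift above the threshold $1-1/(2H)$ \cite{BDG}.

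Our main result, Theorem~\ref{main}, closes this gap at the level of laws. For every $H\in(1/2,1)$, every bounded Borel drift, and every bounded, uniformly elliptic, $\alpha$-H\"older $\sigma$ with $\alpha>1/H-1$, equation \eqref{sde} has a weak solution with a unique law, and \eqref{goal} decays polynomially in the mesh. To our knowledge, the uniqueness statement is new even when $\sigma$ is the identity matrix, and even when $b=0$. We also obtain uniqueness in law under local assumptions and for equations with delay.

The proof writes $B$ as a superposition of independent ramps, one for each time interval, following Takenaka \cite{Takenaka}. Ramps contained in $[s,t]$ do not affect the increments of $B$ outside $[s,t]$. We compare the solution and the scheme over $[s,t]$ in total variation, conditionally on the past and on \emph{all other ramps}. These conditional errors add up along a partition, as they would for a Markov chain, and we show that their maximum over short intervals satisfies a contraction inequality. Several ingredients are borrowed. Contraction of a maximal discrepancy is the scheme of \cite{SV} and of Bass and Perkins \cite{BP}. Freezing the coefficient to expose a Gaussian variable is familiar from Fournier and Printems \cite{FP}. Splitting Riemann sums goes back to Young \cite{Young}, and its combination with conditioning to L\^e \cite{Le}. What we add is the conditional distance, and the observation that each term of the split Riemann sum can be tested against it.

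Section~\ref{sec:pre} fixes the definitions. Section~\ref{sec:main} states the main result, and Section~\ref{sec:rem} discusses its scope. The proof occupies Section~\ref{sec:proof}, and Section~\ref{sec:ex} gives two applications. Existence is proved in the Appendix.

\section{Preliminaries}\label{sec:pre}

\subsection{Notation}

We write $|\cdot|$ for the Euclidean and Frobenius norms. A path $x$ has values $x_t$, increments $x_{s,t}=x_t-x_s$, and $\beta$-H\"older seminorm $[x]_\beta$ on the time set under discussion. The space $C([0,T];\R^n)$ carries the supremum norm. The total variation distance is $d_\TV(\mu,\nu)=\sup_A|\mu(A)-\nu(A)|$. The L\'evy--Prokhorov distance $d_\LP(\mu,\nu)$ is the infimum of all $\ep>0$ such that $\mu(A)\le\nu(A^\ep)+\ep$ for every Borel set $A$, where $A^\ep$ is the $\ep$-neighborhood of $A$. We have $d_\LP\le d_\TV$, and $d_\LP(\Law(U),\Law(V))\le\ep$ whenever $\bP(\|U-V\|>\ep)\le\ep$.

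We use the Young--Lo\`eve inequality \cite{Young}: if $\theta+\beta>1$, then
\begin{equation}\label{young}
\Big|\int_s^t y\,\dd x-y_sx_{s,t}\Big|\le C_{\theta+\beta}[y]_\theta[x]_\beta(t-s)^{\theta+\beta}.
\end{equation}
It also holds on a finite time set, with the integral read as the left-point sum.

\subsection{Weak solutions}

We take $B$ to be indexed by $\R$, with $B_0=0$, independent components and $\E|B_{s,t}|^2=d\,|t-s|^{2H}$.

\begin{definition}\label{def}
A \emph{weak solution} of \eqref{sde} is a pair $(X,B)$ of continuous processes on some probability space, with $B$ as above, such that:
\begin{itemize}
\item[(a)] for each $t\in[0,T]$, the paths $X|_{[0,t]}$ and $B$ are conditionally independent given $B|_{(-\infty,t]}$;
\item[(b)] almost surely, $X$ is $\beta$-H\"older for every $\beta<H$;
\item[(c)] almost surely, $X_t=\xi+\int_0^tb(\tau,X_\tau)\,\dd\tau+\int_0^t\sigma(X_\tau)\,\dd B_\tau$ for all $t\in[0,T]$.
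\end{itemize}
\end{definition}

\begin{remark}
Condition (a) is compatibility in the sense of Kurtz \cite{Kurtz}. It holds if $X$ is adapted to $B$. It also holds if $X$ is adapted to a filtration for which the Wiener process in the Mandelbrot--Van Ness representation of $B$ is a Wiener process. A solution defined through the one-sided Volterra representation satisfies (a) once $B|_{(-\infty,0)}$ is adjoined, conditionally independently of $X$ given $B|_{[0,\infty)}$. Thus the usual notions of weak solution are covered.
\end{remark}

\subsection{Euler--Maruyama scheme}

Let $\pi=\{0,h,2h,\dots,T\}$ be a uniform partition with mesh $h\le1$. Its elements are called grid points, and $\lfloor\tau\rfloor$ denotes the largest grid point not exceeding $\tau$. The scheme is
\begin{equation}\label{euler}
X^\pi_0=\xi,\qquad X^\pi_{r+h}=X^\pi_r+\int_r^{r+h}b(\tau,X^\pi_r)\,\dd\tau+\sigma(X^\pi_r)B_{r,r+h},\quad r\in\pi\setminus\{T\}.
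\end{equation}
Its piecewise linear interpolation is $\poly[X^\pi]$.

\section{Main result: Uniqueness in law and weak approximation}\label{sec:main}

\begin{assumption}\label{ass}
The maps $b:[0,T]\times\R^n\to\R^n$ and $\sigma:\R^n\to\R^{n\times d}$ are Borel, and there are $K\ge1$ and $\alpha\in(1/H-1,1]$ such that, for all $t,x,y$:
\begin{itemize}
\item[(G)] $|b(t,x)|\le K$ and $|\sigma(x)|\le K$;
\item[(C)] $|\sigma(x)-\sigma(y)|\le K|x-y|^\alpha$;
\item[(E)] $\sigma(x)\sigma(x)^\top\ge K^{-2}I_n$.
\end{itemize}
\end{assumption}

Under this assumption the following numbers are positive:
\[
\kappa:=(1+\alpha)H-1,\qquad \gamma_*:=\min\{\kappa,\,H(1-H)\}.
\]

\begin{theorem}\label{main}
Let $H\in(1/2,1)$ and let Assumption~\ref{ass} hold.
\begin{itemize}
\item[(i)] Equation \eqref{sde} has a weak solution, and the law of $(X,B)$ is the same for all weak solutions. Moreover, $(\poly[X^\pi],B)$ converges in law to $(X,B)$ as $h\downarrow0$.
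\item[(ii)] For every $\gamma<\gamma_*$ and all grid points $t_1<\dots<t_k$,
\[
d_\TV\big(\Law(X_{t_1},\dots,X_{t_k}),\Law(X^\pi_{t_1},\dots,X^\pi_{t_k})\big)\le Ck\,h^\gamma .
\]
\item[(iii)] For every $\gamma<\gamma_*H/(1+H)$,
\[
d_\LP\big(\Law(X),\Law(\poly[X^\pi])\big)\le Ch^\gamma .
\]
\end{itemize}
The constant $C$ depends only on $\gamma,H,\alpha,K,n,d$ and $T$.
\end{theorem}

As in \cite{HT}, local hypotheses suffice for the qualitative statements.

\begin{corollary}\label{local}
Let $D\subset\R^n$ be open and convex, with $\xi\in D$. Suppose that $b$ is Borel, that $b(t,\cdot)$ is locally bounded on $D$ uniformly in $t$, and that $\sigma$ is locally $\alpha$-H\"older on $D$ with $\alpha>1/H-1$. Suppose also that $\sigma\sigma^\top$ is invertible at each point of $D$. Extend both coefficients by zero outside $D$. If $(X,B)$ is a weak solution with values in $D$, then $(\poly[X^\pi],B)$ converges in law to $(X,B)$. In particular, all such solutions have the same law.
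\end{corollary}

\begin{proof}
Let $O$ be a bounded open convex set with $\xi\in O$ and $\overline O\subset D$. Composing the coefficients with the nearest-point projection onto $\overline O$ gives coefficients that satisfy Assumption~\ref{ass}. By Proposition~\ref{exist}, the modified equation has a weak solution $\widetilde X$ which agrees with $X$ until $X$ leaves $O$. Let $\ep$ be the probability that $X$ leaves $O$ by time $T$. Then $\bP(X\ne\widetilde X)\le\ep$, and $\widetilde X$ leaves $O$ with probability $\ep$.

By Theorem~\ref{main}(i), the modified scheme converges in law to $\widetilde X$, jointly with $B$. The paths contained in $O$ form an open set, so the modified scheme leaves $O$ with probability at most $\ep+o(1)$. If it does not leave $O$, it equals the original scheme. Hence the L\'evy--Prokhorov distance between the laws of $(\poly[X^\pi],B)$ and $(X,B)$ is at most $2\ep+o(1)$. Finally, $\ep\to0$ as $O\uparrow D$.
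\end{proof}

\section{Remarks on the main result}\label{sec:rem}

\subsection{On the generality of the setting}

Since $X$ and $B$ are H\"older of every order below $H$, Young's condition for $\int\sigma(X)\,\dd B$ reads $\alpha H+H>1$. This is the restriction in Assumption~\ref{ass}, so the theorem covers the whole Young range. For $H=3/4$, for instance, it allows $\alpha>1/3$ and a Borel drift. The results quoted in the introduction need $\alpha>2/3$ without drift, and a drift of H\"older order above $1/3$ with smooth $\sigma$. Those results give pathwise uniqueness, which we do not claim. Nor do we treat $H\le1/2$.

\subsection{On the sharpness of the results}

Ellipticity cannot be dropped. Take $n=d=1$, $b=0$, $\xi=0$ and $\sigma(x)=|x|^\alpha\wedge1$ with $1/H-1<\alpha<1$. Put $F(x)=\int_0^x\dd y/\sigma(y)$. Then both $0$ and $F^{-1}(B)$ are solutions.

Unlike in the Brownian case, the drift cannot be an arbitrary bounded functional of the past.

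\begin{example}
Let $n=d=1$, $\sigma=1$, $\xi=0$ and $T=1$. On every interval $I$ there is a Borel function $w$ with $|w|\le1$ such that the increments on $I$ of $B$ and of $B+\int_0^\cdot w$ have singular laws. Otherwise, the Cameron--Martin and closed graph theorems would give
\[
\Big|\int_Iw\varphi\,\dd\tau\Big|\le C\|w\|_\infty\Big\|\int_I\varphi\,\dd B\Big\|_{L^2}
\]
for all bounded $w$ and all step functions $\varphi$. This fails when $w=\varphi$ alternates rapidly between $\pm1$, because $H>1/2$.

Glue such functions together on the intervals $[1/(k+1),1/k]$, and set $w(0)=0$. For each $k$ choose a set $A_k$ of paths, determined by the increments on the $k$-th interval, with $\bP(B\in A_k)=0$ and $\bP(B+\int_0^\cdot w\in A_k)=1$. The drift $b(t,x)=w(t)\mathbf 1_{\liminf_kA_k}(x)$ is bounded and progressively measurable. Both $B$ and $B+\int_0^\cdot w$ solve the resulting equation, and their laws differ.
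\end{example}

We do not know whether the rates are optimal. For $\alpha=1$ and $H\le(\sqrt5-1)/2$ we have $\gamma_*=2H-1$, which is the classical strong order for smooth coefficients \cite{NN}.

\section{Proof of the main result: A conditional total variation approach}\label{sec:proof}

We first outline the argument. Restart the scheme from $X_s$ at a grid point $s$. Let $\cD(s,t)$ measure how well its value at time $t$ can be distinguished from $X_t$ by an observer who knows the past up to $s$ and every ramp not contained in $[s,t]$. This observer knows all increments of $B$ after $t$, so later steps of the scheme cannot increase the error.

To estimate $\cD(s,t)$, we expand both processes around the Gaussian process with frozen coefficient. Each term of the expansion depends on at most three values of the process, and on noise that the observer is allowed to know. The sizes of the terms add up to roughly $(t-s)^{1-H}$. For the maximum $\cD(\delta)$ over intervals of length at most $\delta$, this gives
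\[
\cD(\delta)\lesssim\delta^{1-H}\cD(\delta)+h^{\gamma_*},
\]
up to an arbitrarily small power of $h^{-1}$. We then take $\delta$ to be a small power of $h$.

A bounded Lipschitz function is H\"older of every lower order, and $\gamma_*$ is continuous in $\alpha$. We therefore assume $\alpha<1$ throughout.

\subsection{Decomposition of the noise}

Identify $(u,v)\in\R^2$, $u<v$, with the interval $[u,v]$. Let $\cW$ be an $\R^d$-valued white noise on the set of intervals, with control measure
\[
\mu(\dd u\,\dd v)=c_H(v-u)^{2H-4}\,\dd u\,\dd v,\qquad c_H=H(2H-1)(2-2H)(3-2H).
\]
For $s\le t$ put
\begin{equation}\label{rep}
B_{s,t}=\int\big|[s,t]\cap[u,v]\big|\,\cW(\dd u\,\dd v),
\end{equation}
where $|\cdot|$ denotes length. The intervals containing two given points at distance $z$ have $\mu$-measure
\[
c_H\int_z^\infty(\ell-z)\ell^{2H-4}\,\dd\ell=H(2H-1)z^{2H-2}.
\]
By Fubini's theorem, \eqref{rep} therefore has the covariance of fractional Brownian motion. This is a form of the construction in \cite{Takenaka}.

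Split $B_{s,t}=N_{s,t}+A_{s,t}$, where $N_{s,t}$ is the contribution to \eqref{rep} of the intervals contained in $[s,t]$. The two parts are independent, and each has $L^k$ norm at most $C_k(t-s)^H$. Moreover, $N_{s,t}$ has the law $\Gamma_{t-s}$, where $\Gamma_L$ is centered Gaussian with covariance
\[
c_H\int_0^L(L-\ell)\ell^{2H-2}\,\dd\ell\;I_d=(1-H)(3-2H)L^{2H}I_d .
\]

\begin{lemma}\label{extend}
Let $(X,B)$ satisfy Definition~\ref{def}(a). On an extension of the probability space there is a white noise $\cW$ satisfying \eqref{rep} with the following property. For each $t\in[0,T]$, its restriction to $\{u\ge t\}$ is independent of the $\sigma$-algebra $\cF_t$ generated by $X|_{[0,t]}$ and by its restriction to $\{u<t\}$.
\end{lemma}

\begin{proof}
A white noise is determined by countably many Gaussian coordinates. We can thus sample $\cW$ from its conditional law given $B$, conditionally independently of $X$. For a bounded function $\varphi$ of $X|_{[0,t]}$,
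\[
\E[\varphi\mid\cW]=\E[\varphi\mid B]=\E\big[\varphi\mid B|_{(-\infty,t]}\big].
\]
The last expression depends only on $\cW|_{\{u<t\}}$, which is independent of $\cW|_{\{u\ge t\}}$. The claim follows.
\end{proof}

For use in Section~\ref{sec:ex}, we work in the following slightly more general setting until the end of Section~\ref{sec:comp}.
\begin{itemize}
\item[(S1)] $(\cF_t)_{t\in[0,T]}$ is a filtration, $\cW|_{\{u<t\}}$ is $\cF_t$-measurable, and $\cW|_{\{u\ge t\}}$ is independent of $\cF_t$.
\item[(S2)] The coefficients $b(t,x)$ and $\sigma_t(x)$ may be random, but are $\cF_0$-measurable, jointly with $(t,x)$. They satisfy (G), (C) and (E) for every $t$. For each $\beta<H$ we have $|\sigma_t(x)-\sigma_s(x)|\le M_\beta|t-s|^{\alpha\beta}$, where $M_\beta$ has finite moments of all orders.
\item[(S3)] $X$ is adapted, is $\beta$-H\"older for all $\beta<H$, and solves $\dd X_t=b(t,X_t)\,\dd t+\sigma_t(X_t)\,\dd B_t$.
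\end{itemize}
Constants may depend on $H,\alpha,K,n,d,T$ and the moments of the $M_\beta$. They do not depend on $h$ or on the choice of solution. For $s<t$ define
\[
\cG_{s,t}:=\cF_s\vee\sigma\big(\cW|_{\{v>t\}}\big).
\]
This $\sigma$-algebra contains the noise on every interval not contained in $[s,t]$, and it grows when $[s,t]$ shrinks. The following facts are immediate from (S1) and \eqref{rep}.
\begin{itemize}
\item[(F1)] $N_{s,t}$ is independent of $\cG_{s,t}$.
\item[(F2)] $A_{s,t}$ is $\cG_{s,t}$-measurable. So are $B_{a,e}$ and $A_{a,e}$ whenever $e\le s$ or $a\ge t$.
\end{itemize}
A \emph{test function for $[s,t]$} is a $\cG_{s,t}\otimes\mathcal B(\R^n)$-measurable random function $f$ on $\R^n$ with $|f|\le1$. It is then a test function for every subinterval.

\subsection{Gaussian approximation on a single interval}

In this subsection $Z$ is either $X$, or the scheme \eqref{euler} with $\sigma_r$ in place of $\sigma$, started at a grid point $s$ from an $\cF_s$-measurable value. For the scheme, all times are grid points. Put $\bar Z_\tau=X_\tau$ in the first case and $\bar Z_\tau=Z_{\lfloor\tau\rfloor}$ in the second. Set
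\[
\Sigma_t:=\sigma_t(Z_t),\qquad R_{s,t}:=Z_{s,t}-\int_s^tb(\tau,\bar Z_\tau)\,\dd\tau-\Sigma_sB_{s,t}.
\]

\begin{lemma}\label{apriori}
If $\beta<H$ and $(1+\alpha)\beta>1$, then
\[
[Z]_\beta+[\Sigma]_{\alpha\beta}+\sup_{s<t}\frac{|R_{s,t}|}{(t-s)^{(1+\alpha)\beta}}\le C\big(1+[B]_\beta+M_\beta\big)^C .
\]
In particular, the left side has moments of all orders, bounded uniformly in $h$.
\end{lemma}

\begin{proof}
We have $[\Sigma]_{\alpha\beta}\le K[Z]_\beta^\alpha+M_\beta$. By \eqref{young}, $|R_{s,t}|\le C[\Sigma]_{\alpha\beta}[B]_\beta(t-s)^{(1+\alpha)\beta}$. Hence
\[
[Z]_\beta\le C\big(1+[B]_\beta+([Z]_\beta^\alpha+M_\beta)[B]_\beta\big).
\]
Since $[Z]_\beta<\infty$ and $\alpha<1$, the bound follows. The variable $[B]_\beta$ has all moments by Kolmogorov's criterion.
\end{proof}

Let $f$ be a test function for $[s,t]$ and let $q\in[s,t)$. For $z\in\R^n$ and a matrix $S$ with $|S|\le K$ and $SS^\top\ge K^{-2}I_n$, define
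\[
g_q(z,S):=\int f(z+SA_{q,t}+Sw)\,\Gamma_{t-q}(\dd w).
\]
By (F1), $\E[f(U+SB_{q,t})\mid\cG_{q,t}]=g_q(U,S)$ whenever $U$ and $S$ are $\cG_{q,t}$-measurable. Differentiating a non-degenerate Gaussian density in its mean and covariance gives
\begin{align}
|\nabla_z^jg_q(z,S)|&\le C(t-q)^{-jH},\qquad j=1,2,\label{gz}\\
|g_q(z,S)-g_q(z,S')|&\le C|S-S'|\big(1+|A_{q,t}|(t-q)^{-H}\big).\label{gS}
\end{align}
For $s\le p<q<t$, conditioning on $\cG_{q,t}$ yields
\begin{equation}\label{step}
\E f(Z_q+\Sigma_qB_{q,t})-\E f(Z_p+\Sigma_pB_{p,t})=\E\,\Theta_{p,q}(Z),
\end{equation}
where
\[
\Theta_{p,q}(Z):=g_q(Z_q,\Sigma_q)-g_q(Z_p+\Sigma_pB_{p,q},\Sigma_p).
\]

The \emph{grid midpoint} of an interval of at least two steps is a grid point nearest to its center. It divides the interval into two parts, each with between $1/3$ and $2/3$ of the total length.

\begin{lemma}\label{gauss}
For every test function $f$ for $[s,t]$,
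\[
\big|\E[f(Z_t)-f(Z_s+\Sigma_sB_{s,t})]\big|\le C(t-s)^{1-H}.
\]
\end{lemma}

\begin{proof}
Fix $\beta$ as in Lemma~\ref{apriori}, so that $(1+\alpha)\beta>1$ and $\alpha\beta>1-H$. That lemma gives
\[
\E|Z_{p,q}-\Sigma_pB_{p,q}|\le C(q-p),\qquad\|\Sigma_q-\Sigma_p\|_{L^2}\le C(q-p)^{1-H}.
\]
If $t-q\ge(t-p)/3$, then \eqref{gz} and \eqref{gS} show that
\begin{equation}\label{crude}
\E|\Theta_{p,q}(Z)|\le C(t-p)^{1-H}.
\end{equation}

Suppose that $Z=X$, and take $p_j=t-2^{-j}(t-s)$. Sum \eqref{step} and \eqref{crude} over the pairs $(p_j,p_{j+1})$. If $f$ is continuous in $x$, then $\E f(Z_{p_j}+\Sigma_{p_j}B_{p_j,t})\to\E f(Z_t)$, and the claim follows. Test functions continuous in $x$ are dense among all test functions in $L^1$ of any finite measure on $\cG_{s,t}\otimes\mathcal B(\R^n)$. So the claim holds for every $f$.

For the scheme, let $p_0=s$ and let $p_{j+1}$ be the grid midpoint of $[p_j,t]$, until $p_J=t-h$. Sum as before. In the last step, $Z_t$ differs from $Z_{p_J}+\Sigma_{p_J}B_{p_J,t}$ by an $\cF_{p_J}$-measurable vector of norm at most $Kh$. By \eqref{gz}, this changes the expectation by at most $Ch^{1-H}$.
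\end{proof}

\begin{lemma}\label{time}
Let $0\le r_0<r\le\tau\le T$, and let $f$ be a test function for $[r_0,\tau]$. Then
\[
\big|\E[f(X_\tau)-f(X_r)]\big|\le C(\tau-r_0)^{1-H}+C\Big(\frac{\tau-r}{r-r_0}\Big)^H .
\]
\end{lemma}

\begin{proof}
Apply Lemma~\ref{gauss} on $[r_0,\tau]$ and on $[r_0,r]$. It remains to compare $f$ at the two points $X_{r_0}+\Sigma_{r_0}B_{r_0,r}$ and $X_{r_0}+\Sigma_{r_0}B_{r_0,r}+\Sigma_{r_0}B_{r,\tau}$. By (F2), the shift $\Sigma_{r_0}B_{r,\tau}$ is $\cG_{r_0,r}$-measurable. Conditioning on $\cG_{r_0,r}$ and using \eqref{gz} bounds the difference of expectations by $C(r-r_0)^{-H}\E|B_{r,\tau}|$.
\end{proof}

\subsection{Error estimate between the weak solution and the scheme}\label{sec:comp}

For a grid point $s$, let $Y^{s,x}$ be the scheme started from $x$ at time $s$, and put $Y^s:=Y^{s,X_s}$. For grid points $s<t$ define
\[
\cD(s,t):=\sup_f\big|\E[f(X_t)-f(Y^s_t)]\big|,\qquad \cD(\delta):=\max_{0<t-s\le\delta}\cD(s,t)\le2,
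\]
where $f$ runs over the test functions for $[s,t]$ and $\delta\ge h$. We set $\cD(s,s)=0$.

Given grid points $s=q_0\le q_1\le\dots\le q_j$, let $\cH(q_0,\dots,q_j)$ be generated by $\cF_s$ and by the noise on the intervals that lie in none of the $[q_{i-1},q_i]$. By \eqref{rep}, the following holds.
\begin{itemize}
\item[(F3)] $\cH(q_0,\dots,q_j)$ contains $\cG_{s,t}$ for every $t\ge q_j$. The variables $A_{q_{i-1},q_i}$ are measurable with respect to it, and so are $B_{a,e}$ and $A_{a,e}$ for $a\ge q_j$.
\end{itemize}

The next lemma replaces the Markov property.

\begin{lemma}\label{chain}
Let $F$ be an $\cH(q_0,\dots,q_j)\otimes\mathcal B(\R^{nj})$-measurable random function with $|F|\le1$. Then
\[
\big|\E[F(X_{q_1},\dots,X_{q_j})-F(Y^s_{q_1},\dots,Y^s_{q_j})]\big|\le\sum_{i=1}^j\cD(q_{i-1},q_i).
\]
\end{lemma}

\begin{proof}
We may assume that the $q_i$ are distinct. Set
\[
f_i(x):=F\big(X_{q_1},\dots,X_{q_{i-1}},x,Y^{q_i,x}_{q_{i+1}},\dots,Y^{q_i,x}_{q_j}\big).
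\]
The scheme $Y^{q_i,x}$ uses only increments of $B$ after $q_i$, and $\cH(q_0,\dots,q_j)\subset\cG_{q_{i-1},q_i}$. By (F2), $f_i$ is a test function for $[q_{i-1},q_i]$. The flow property of the scheme gives $f_{i}(Y^{q_{i-1}}_{q_i})=f_{i-1}(X_{q_{i-1}})$ for $i\ge2$. Hence the difference inside the expectation equals $\sum_i\big(f_i(X_{q_i})-f_i(Y^{q_{i-1}}_{q_i})\big)$.
\end{proof}

For a random or deterministic quantity $U$ and a number $\varrho>0$, write $U\prec\varrho$ if
\[
\|U\|_{L^k}\le C_{k,\ep}\,h^{-\ep}\varrho\qquad\text{for all }k\ge1\text{ and }\ep>0.
\]
The constants must be uniform in all times and test functions involved. By the inequalities of H\"older and Minkowski, such bounds can be multiplied and added. Taking $\beta$ close to $H$ in Lemma~\ref{apriori}, we get for $t-s\ge h$
\begin{equation}\label{sizes}
B_{s,t},\,A_{s,t},\,Z_{s,t}\prec(t-s)^H,\qquad\Sigma_t-\Sigma_s\prec(t-s)^{\alpha H},\qquad R_{s,t}\prec(t-s)^{1+\kappa}.
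\end{equation}

Fix $\delta\ge h$ and a grid point $s$. Consider a quantity $U(Z)$ defined for both $Z=X$ and $Z=Y^s$. We call it \emph{elementary of size $\varrho$} if $U(Z)\prec\varrho$ for both processes and
\[
U(Z)=F(Z_{q_1},Z_{q_2},Z_{q_3})
\]
for some grid points $s\le q_1\le q_2\le q_3\le s+\delta$ and a single $\cH(s,q_1,q_2,q_3)$-measurable random function $F$. In that case
\begin{equation}\label{elem}
\E U(X)-\E U(Y^s)\prec\varrho\,(\cD(\delta)+h).
\end{equation}
Indeed, truncate $F$ at the levels $\pm\varrho h^{-\ep}$. By Lemma~\ref{chain}, the truncated function contributes at most $3\varrho h^{-\ep}\cD(\delta)$. The truncation error is at most $C_\ep\varrho h$, by Markov's inequality with a sufficiently high moment.

\begin{proposition}\label{key}
Uniformly in $\delta\in[h,1]$,
\begin{equation}\label{contr}
\cD(\delta)\prec\delta^{1-H}\cD(\delta)+h^{\gamma_*}.
\end{equation}
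Consequently, $\cD(h^\lambda)\prec h^{\gamma_*}$ for each fixed $\lambda\in(0,1)$.
\end{proposition}

\begin{proof}
The consequence follows from \eqref{contr} with $\delta=h^\lambda$. For any $\ep<\lambda(1-H)$, the factor $C_\ep h^{-\ep}\delta^{1-H}$ is at most $1/2$ when $h$ is small, and the first term can be absorbed. For the remaining $h$, use $\cD\le2$.

To prove \eqref{contr}, fix grid points $s<t\le s+\delta$ and a test function $f$ for $[s,t]$. Let $Z$ be $X$ or $Y^s$.

\medskip\noindent
\underline{Step 1. Reduction to one scale.}
Put $p_0=s$ and let $p_{j+1}$ be the grid midpoint of $[p_j,t]$, until $p_J=t-h$. By \eqref{step}, and Lemma~\ref{gauss} on $[t-h,t]$,
\[
\E f(Z_t)=\E f\big(X_s+\sigma_s(X_s)B_{s,t}\big)+\sum_{j<J}\E\,\Theta_{p_j,p_{j+1}}(Z)+O(h^{1-H}).
\]
The first term is the same for both processes. Also $J\le C\log(2/h)$, and the lengths $t-p_j$ decrease geometrically. It is therefore enough to show, for $(p,q)=(p_j,p_{j+1})$ and $L=t-p$, that
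\begin{equation}\label{onescale}
\E\,\Theta_{p,q}(X)-\E\,\Theta_{p,q}(Y^s)\prec L^{1-H}\cD(\delta)+h^{\gamma_*}.
\end{equation}
Note that $L\ge h$ and $t-q\ge L/3$.

Write $S=\Sigma_p$ and $g(z)=g_q(z,S)$. The function $g$ depends on $Z$ only through $Z_p$. We have
\[
\Theta_{p,q}(Z)=\big[g_q(Z_q,\Sigma_q)-g_q(Z_q,S)\big]+\big[g(V_q)-g(V_p)\big],\qquad V_r:=Z_r+SB_{r,q}.
\]
By (F3), \eqref{gS} and \eqref{sizes}, the first bracket is elementary of size $L^{\alpha H}$, with the points $p,q$. Since $\alpha H>1-H$, \eqref{elem} shows that it satisfies \eqref{onescale}.

\medskip\noindent
\underline{Step 2. Taylor expansion.}
In what follows, $r$ runs over the grid points in $[p,q)$. We have
\[
V_{r,r+h}=(\Sigma_r-S)B_{r,r+h}+\int_r^{r+h}b(\tau,\bar Z_\tau)\,\dd\tau+R_{r,r+h}\prec L^{\alpha H}h^H+h .
\]
Regard $\nabla g$ as a row vector and put $G_r:=\nabla g(V_r)(\Sigma_r-S)$. Taylor's formula gives
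\begin{equation}\label{taylor}
g(V_q)-g(V_p)=\sum_rG_rB_{r,r+h}+\sum_r\int_r^{r+h}\nabla g(V_r)\,b(\tau,\bar Z_\tau)\,\dd\tau+\mathcal E .
\end{equation}
By \eqref{gz} and \eqref{sizes}, the remainder satisfies
\begin{align*}
\mathcal E&\prec\frac Lh\Big(L^{-H}h^{1+\kappa}+L^{-2H}\big(L^{2\alpha H}h^{2H}+h^2\big)\Big)\\
&=L^{1-H}h^\kappa+L^{2\alpha H}(h/L)^{2H-1}+hL^{1-2H}.
\end{align*}
We have $\kappa\le2H-1$, $\kappa\le2\alpha H$ and $L\ge h$. Hence $\mathcal E\prec h^\kappa+h^{2-2H}\le2h^{\gamma_*}$.

\medskip\noindent
\underline{Step 3. The Young sum.}
Split $[p,q]$ at its grid midpoint, and keep splitting the resulting intervals until only single steps remain. Each split of an interval $[a,e]$ at $c$ changes the left-point sum by $(G_c-G_a)B_{c,e}$. Since $G_p=0$,
\begin{equation}\label{sew}
\sum_rG_rB_{r,r+h}=\sum_{(a,c,e)}(G_c-G_a)B_{c,e},
\end{equation}
where the sum on the right runs over all splits.

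Fix a split and put $\eta=e-a$. The corresponding term is not yet elementary, because
\[
V_a=Z_a+S\big(N_{a,c}+A_{a,c}+B_{c,q}\big)
\]
contains $N_{a,c}$. We integrate this variable out, and set
\[
\overline G_a:=\int\nabla g\big(Z_a+S(w+A_{a,c}+B_{c,q})\big)\,\Gamma_{c-a}(\dd w)\;(\Sigma_a-S).
\]
By (F2), the function $g$ and the variables $Z_a$, $\Sigma_a$, $S$, $A_{a,c}$, $B_{c,q}$ and $B_{c,e}$ are all $\cG_{a,c}$-measurable. By (F1), it follows that $\E[G_aB_{c,e}]=\E[\overline G_aB_{c,e}]$.

The quantity $(G_c-\overline G_a)B_{c,e}$ is built from $Z_p,Z_a,Z_c$, the coefficients, $f$, and the variables $A_{q,t}$, $A_{a,c}$, $B_{c,q}$, $B_{c,e}$. By (F3), everything in this list other than the three values of $Z$ is $\cH(s,p,a,c)$-measurable. To find its size, note that $V_{a,c}\prec\eta^H$ and $\Sigma_a-S\prec L^{\alpha H}$. Thus \eqref{gz} gives
\[
G_c-G_a\prec L^{-2H}\eta^HL^{\alpha H}+L^{-H}\eta^{\alpha H},\qquad G_a-\overline G_a\prec L^{-2H}\eta^HL^{\alpha H}.
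\]
Since $\eta\le L$ and $\alpha\le1$, each of these terms is at most $L^{-H}\eta^{\alpha H}$. Hence $(G_c-\overline G_a)B_{c,e}$ is elementary of size $L^{-H}\eta^{1+\kappa}$.

The intervals of the $i$-th generation do not overlap and have length at most $(2/3)^iL$. Since $\kappa>0$, the sizes add up to at most
\[
CL^{1+\kappa-H}=CL^{\alpha H}\le CL^{1-H}.
\]
By \eqref{elem}, the sum \eqref{sew} satisfies \eqref{onescale}.

\medskip\noindent
\underline{Step 4. The drift.}
By (F3) and \eqref{gz}, the quantity $\int_r^{r+h}\nabla g(V_r)\,b(\tau,Z_r)\,\dd\tau$ is elementary of size $hL^{-H}$, with the points $p,r$. These sizes add up to at most $L^{1-H}$. For $Z=Y^s$, these quantities are exactly the drift terms in \eqref{taylor}. For $Z=X$, it remains to prove that
\begin{equation}\label{drift}
\sum_r\int_r^{r+h}\E\big[\nabla g(V_r)\big(b(\tau,X_\tau)-b(\tau,X_r)\big)\big]\,\dd\tau\prec h^{H(1-H)} .
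\end{equation}

Put $\ell=h^H$. Then $\ell\ge h$ and $\ell^{1-H}=(h/\ell)^H=h^{H(1-H)}$. The terms with $r<p+\ell$ contribute at most
\[
C\min\{L,\ell\}\,L^{-H}\le C\ell^{1-H}.
\]
If other terms are present, then $L\ge\ell$. For such a term put $r_0=r-\ell\ge p$, and replace $V_r$ by
\[
V'_r:=X_{r_0}+SB_{r+h,q}.
\]
Since $V_r-V'_r\prec\ell^H$, the total cost of these replacements is $\prec L^{1-2H}\ell^H\le\ell^{1-H}$.

For $\tau\in[r,r+h]$, both $g$ and $V'_r$ are $\cG_{r_0,\tau}$-measurable by (F2). So $x\mapsto C^{-1}L^H\nabla g(V'_r)\,b(\tau,x)$ is a test function for $[r_0,\tau]$. By Lemma~\ref{time}, the remaining terms contribute at most
\[
CL^{1-H}\big(\ell^{1-H}+(h/\ell)^H\big)\le Ch^{H(1-H)}.
\]
This proves \eqref{drift}, and with it \eqref{onescale} and \eqref{contr}.
\end{proof}

\begin{proposition}\label{joint}
Let $\zeta$ be bounded and $\cF_0$-measurable. Let $\Psi$ be a bounded Lipschitz function of finitely many values of two paths. Then, as $h\downarrow0$,
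\[
\E\big[\zeta\,\big(\Psi(X,B)-\Psi(\poly[Y^0],B)\big)\big]\to0 .
\]
\end{proposition}

\begin{proof}
Take $\delta=h^\lambda$ with $0<\lambda<\gamma_*$. Choose grid points $0=q_0<\dots<q_j=T$ with gaps at most $\delta$ and with $j\le C/\delta$. Move each time at which $\Psi$ evaluates its first argument to the nearest $q_i$. By Lemma~\ref{apriori}, the resulting error tends to zero.

Next, in each value of $B$ used by $\Psi$, delete from \eqref{rep} the intervals contained in one of the $[q_{i-1},q_i]$. These intervals have length at most $\delta$. The resulting error therefore tends to zero in $L^2$, by dominated convergence.

After these changes, Lemma~\ref{chain} applies. Together with Proposition~\ref{key}, it bounds the expectation by $C\delta^{-1}\cD(\delta)\prec h^{\gamma_*-\lambda}$, which tends to zero.
\end{proof}

\subsection{Completion of the proof of the main result}

\begin{proof}[Proof of Theorem~\ref{main}]
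By Lemma~\ref{extend}, every weak solution can be placed in the setting (S1)--(S3), with $M_\beta=0$ and $Y^0=X^\pi$.

\medskip\noindent
\underline{Proof of (i).} Existence is Proposition~\ref{exist} with $O=\emptyset$ and $X\equiv\xi$. The laws of $(\poly[X^\pi],B)$ are tight by Lemma~\ref{apriori}. By Proposition~\ref{joint}, they converge to the law of $(X,B)$ for any weak solution. They do not depend on the solution, so this law is unique.

\medskip\noindent
\underline{Proof of (ii).} Choose $0<\lambda<\min\{1,\gamma_*-\gamma\}$. Add at most $Ch^{-\lambda}$ grid points to $0,t_1,\dots,t_k$ so that all gaps are at most $h^\lambda$. By Lemma~\ref{chain} and Proposition~\ref{key}, the total variation distance is at most
\[
(k+Ch^{-\lambda})\,\cD(h^\lambda)\le Ck\,h^\gamma .
\]

\medskip\noindent
\underline{Proof of (iii).} Put $\delta=h^{\gamma_*/(1+H)}$. Choose at most $C/\delta$ grid points, including $0$ and $T$, with gaps at most $\delta$. Let $\Pi$ denote linear interpolation through these points. By Lemma~\ref{chain} and Proposition~\ref{key},
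\[
d_\TV\big(\Law(\Pi X),\Law(\Pi X^\pi)\big)\prec h^{\gamma_*}/\delta=\delta^H .
\]
For $\beta<H$ we also have
\[
\|X-\Pi X\|_\infty\le[X]_\beta\delta^\beta,\qquad\|\poly[X^\pi]-\Pi X^\pi\|_\infty\le[X^\pi]_\beta\delta^\beta .
\]
By Lemma~\ref{apriori} and Markov's inequality, the two corresponding L\'evy--Prokhorov distances are $\prec\delta^H$. The triangle inequality completes the proof.
\end{proof}

\section{Applications to examples}\label{sec:ex}

\subsection{Rank-based particle systems}

Consider $n$ particles satisfying
\[
\dd X^i_t=\sum_{k=1}^ng_k\mathbf 1\{X^i_t\text{ has rank }k\}\,\dd t+\dd B^i_t,\qquad i=1,\dots,n,
\]
where $g_1,\dots,g_n\in\R$ and ties are broken by index. The drift is discontinuous, so the H\"older theory does not apply. Theorem~\ref{main} gives weak existence and uniqueness in law for every $H\in(1/2,1)$. The error estimates hold with $\gamma_*=\min\{2H-1,H(1-H)\}$.

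\subsection{Stochastic delay differential equations}

Fix a delay $\vartheta>0$ and a deterministic initial segment on $[-\vartheta,0]$ that is $\beta$-H\"older for every $\beta<H$. Consider
\begin{equation}\label{delay}
\dd X_t=b(t,X_t,X_{t-\vartheta})\,\dd t+\sigma(X_t,X_{t-\vartheta})\,\dd B_t,\qquad t\in[0,T],
\end{equation}
with weak solutions understood as in Definition~\ref{def}.

\begin{theorem}
Suppose that $b$ and $\sigma$ are Borel and satisfy \textup{(G)}, \textup{(C)} and \textup{(E)} on $\R^{2n}$, with $\alpha>1/H-1$. Then the law of $(X,B)$ is the same for all weak solutions of \eqref{delay}.
\end{theorem}

\begin{proof}
Extend the space as in Lemma~\ref{extend}. We show by induction on $k$ that the law of $(X|_{[0,k\vartheta]},B)$ is determined, and that the $\beta$-H\"older seminorms of $X$ on $[-\vartheta,k\vartheta]$ have all moments. This is clear for $k=0$.

On $[k\vartheta,(k+1)\vartheta\wedge T]$, the process $X$ solves the equation with coefficients $b(t,x,X_{t-\vartheta})$ and $\sigma_t(x)=\sigma(x,X_{t-\vartheta})$. These are $\cF_{k\vartheta}$-measurable. After a time shift, (S1)--(S3) hold with $M_\beta=K[X|_{[-\vartheta,k\vartheta]}]_\beta^\alpha$. Lemma~\ref{apriori} gives the moment bounds on the new interval. The scheme $Y^0$ for this equation is a measurable function of $(X|_{[0,k\vartheta]},B)$, so their joint law is determined. Now apply Proposition~\ref{joint}, with $\zeta$ a bounded function of $X|_{[0,k\vartheta]}$. It determines the joint law of $B$ and of $X$ up to the end of the new interval.
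\end{proof}

\appendix
\section{Existence and continuation of weak solutions}

The following compactness argument is of a standard type. Lemma~\ref{gauss} takes the place of Krylov's estimate.

\begin{proposition}\label{exist}
Let Assumption~\ref{ass} hold and let $O\subset\R^n$ be open. Suppose that $(X,B)$ satisfies \textup{(a)} and \textup{(b)} of Definition~\ref{def}, and satisfies \textup{(c)} up to the time $\rho:=T\wedge\inf\{t:X_t\notin O\}$. Then, on some probability space carrying a copy of $(X,B)$, there is a weak solution $(\widetilde X,B)$ with $\widetilde X=X$ on $[0,\rho]$.
\end{proposition}

\begin{proof}
Extend the space as in Lemma~\ref{extend}, and let $\rho_h$ be the first grid point not less than $\rho$. Let $X^h$ equal $X$ on $[0,\rho]$ and be constant on $[\rho,\rho_h]$. After $\rho_h$, let it solve
\[
\dd X^h_\tau=b(\tau,X^h_{\lfloor\tau\rfloor})\,\dd\tau+\sigma(X^h_{\lfloor\tau\rfloor})\,\dd B_\tau .
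\]
Then $X^h|_{[0,t]}$ is a function of $X|_{[0,t]}$ and $B|_{[0,t]}$, so $(X^h,B)$ satisfies (a).

Apply the pathwise bound of Lemma~\ref{apriori} on $[0,\rho]$ and on the grid after $\rho_h$. Within a single step, bound the increments of $X^h$ directly. This shows that $[X^h]_\beta$ has moments bounded uniformly in $h$, for each $\beta<H$. Along a subsequence, $(X^h,X,B,\rho)$ thus converges in law to some $(\widetilde X,X,B,\rho)$. For $X^h$ and $B|_{[0,T]}$, the convergence holds in every H\"older norm of order below $H$. The limit satisfies (b), and $\widetilde X=X$ on $[0,\rho]$.

Condition (a) says that $\E[\varphi(X^h|_{[0,t]})\chi(B)]=0$ for all bounded continuous $\varphi$ and all bounded Borel $\chi$ with $\E[\chi(B)\mid B|_{(-\infty,t]}]=0$. The law of $B$ is fixed, so $\chi$ can be approximated in $L^1$ by bounded continuous functions, uniformly in $h$. Hence (a) passes to the limit.

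To verify (c), we first show that for all Borel $\varphi:[0,T]\times\R^n\to[0,1]$ and all $\ell\in(0,1)$,
\begin{equation}\label{occ}
\limsup_{h\downarrow0}\E\int_{\rho_h}^T\varphi(\tau,X^h_{\lfloor\tau\rfloor})\,\dd\tau\le C\big(\ell^{1-H}+\ell^{-nH}\|\varphi\|_{L^1}\big).
\end{equation}
Let $\ell_h\in[\ell,\ell+h)$ be a multiple of $h$, and put $s=\lfloor\tau\rfloor-\ell_h$. The times $\tau\ge\rho_h$ with $s<\rho_h$ have total length at most $\ell+2h$. For the others, apply Lemma~\ref{gauss} to the scheme started from $X^h_s$, with the test function $\mathbf 1_{\{\rho_h\le s\}}\varphi(\tau,\cdot)$. The frozen Gaussian variable has conditional density at most $C\ell^{-nH}$. Integrating in $\tau$ proves \eqref{occ}.

The right side of \eqref{occ} also bounds $\E\int_\rho^T\varphi(\tau,\widetilde X_\tau)\,\dd\tau$. For continuous $\varphi$ this follows from the convergence in law. It extends to lower semicontinuous $\varphi$ by monotone convergence, and to Borel $\varphi$ by approximation from above in $L^1$.

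Choose continuous $b_k$ with $|b_k|\le K$ and $b_k\to b$ in $L^1_{\mathrm{loc}}$. For a bounded Borel function $a$, set
\[
\Delta_a(x):=\sup_{t\in[\rho,T]}\Big|x_{\rho,t}-\int_\rho^ta(\tau,x_\tau)\,\dd\tau-\int_\rho^t\sigma(x_\tau)\,\dd B_\tau\Big| .
\]
By \eqref{young}, $\Delta_{b_k}(x)$ is continuous in $(x,B,\rho)$ for H\"older norms of order close to $H$. By \eqref{young} again, and the continuity of $b_k$,
\[
\Delta_{b_k}(X^h)\le\int_{\rho_h}^T|b-b_k|(\tau,X^h_{\lfloor\tau\rfloor})\,\dd\tau+o(1),
\]
where the $o(1)$ term tends to zero in probability. Therefore
\[
\E\big[1\wedge\Delta_b(\widetilde X)\big]\le\limsup_{h\downarrow0}\E\int_{\rho_h}^T|b-b_k|(\tau,X^h_{\lfloor\tau\rfloor})\,\dd\tau+\E\int_\rho^T|b-b_k|(\tau,\widetilde X_\tau)\,\dd\tau .
\]
Apply the two occupation bounds with $\varphi=(2K)^{-1}|b-b_k|\mathbf 1_{\{|x|\le m\}}$, and use the moment bounds on $\{|x|>m\}$. Letting $k\to\infty$, then $\ell\downarrow0$ and $m\to\infty$, we obtain $\Delta_b(\widetilde X)=0$ almost surely. This proves (c).
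\end{proof}

\begin{thebibliography}{99}\small
\bibitem{BP} R. F. Bass and E. Perkins, A new technique for proving uniqueness for martingale problems, \emph{Ast\'erisque} 327 (2009).
\bibitem{BDG} O. Butkovsky, K. Dareiotis and M. Gerencs\'er, Approximation of SDEs: a stochastic sewing approach, \emph{Probab. Theory Related Fields} 181 (2021).
\bibitem{BLM} O. Butkovsky, K. L\^e and T. Matsuda, Strong well-posedness and path-by-path uniqueness for fractional SDEs with integrable drifts, arXiv:2611.16344.
\bibitem{BM} O. Butkovsky and L. Mytnik, Weak uniqueness for singular stochastic equations, arXiv preprint, 2024.
\bibitem{CG} R. Catellier and M. Gubinelli, Averaging along irregular curves and regularisation of ODEs, \emph{Stochastic Process. Appl.} 126 (2016).
\bibitem{DG} K. Dareiotis and M. Gerencs\'er, Path-by-path regularisation through multiplicative noise in rough, Young, and ordinary differential equations, \emph{Ann. Probab.} 52 (2024).
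\bibitem{Davie} A. M. Davie, Differential equations driven by rough paths: an approach via discrete approximation, \emph{Appl. Math. Res. Express} (2008).
\bibitem{FP} N. Fournier and J. Printems, Absolute continuity for some one-dimensional processes, \emph{Bernoulli} 16 (2010).
\bibitem{GG} L. Galeati and M. Gerencs\'er, Solution theory of fractional SDEs in complete subcritical regimes, \emph{Forum Math. Sigma} 13 (2025).
\bibitem{GLLT} J. Garz\'on, J. A. Le\'on, J. Lozada and S. Torres, Euler scheme for stochastic functional differential equations driven by H\"older-continuous noises, arXiv:2604.01336.
\bibitem{HT} Y. Hamaguchi and D. Taguchi, A generalized coupling approach for the weak approximation of stochastic functional differential equations, arXiv preprint, December 2024.
\bibitem{Han} Y. Han, Weak uniqueness for the stochastic heat equation with nondegenerate diffusion: the full H\"older regime, arXiv:2611.07310.
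\bibitem{KS} A. Kulik and M. Scheutzow, Well-posedness, stability, and sensitivities for stochastic delay equations: a generalized coupling approach, \emph{Ann. Probab.} 48 (2020).
\bibitem{Kurtz} T. G. Kurtz, Weak and strong solutions of general stochastic models, \emph{Electron. Commun. Probab.} 19 (2014).
\bibitem{Le} K. L\^e, A stochastic sewing lemma and applications, \emph{Electron. J. Probab.} 25 (2020).
\bibitem{Lyons} T. Lyons, Differential equations driven by rough signals (I): an extension of an inequality of L. C. Young, \emph{Math. Res. Lett.} 1 (1994).
\bibitem{MM} T. Matsuda and A. Mayorcas, Pathwise uniqueness for multiplicative Young and rough differential equations driven by fractional Brownian motion, arXiv preprint, 2023.
\bibitem{NN} A. Neuenkirch and I. Nourdin, Exact rate of convergence of some approximation schemes associated to SDEs driven by a fractional Brownian motion, \emph{J. Theoret. Probab.} 20 (2007).
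\bibitem{NO} D. Nualart and Y. Ouknine, Regularization of differential equations by fractional noise, \emph{Stochastic Process. Appl.} 102 (2002).
\bibitem{NR} D. Nualart and A. R\u{a}\c{s}canu, Differential equations driven by fractional Brownian motion, \emph{Collect. Math.} 53 (2002).
\bibitem{SV} D. W. Stroock and S. R. S. Varadhan, \emph{Multidimensional Diffusion Processes}, Springer, 1979.
\bibitem{Takenaka} S. Takenaka, Integral-geometric construction of self-similar stable processes, \emph{Nagoya Math. J.} 123 (1991).
\bibitem{Young} L. C. Young, An inequality of the H\"older type, connected with Stieltjes integration, \emph{Acta Math.} 67 (1936).
\end{thebibliography}

\end{document}
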